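\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Fields generated by values of algebraic functions and a conjecture of Schinzel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $t$ be a rational function of degree at least two on a curve over a number field $k$, and let $P_n$ be a point with $t(P_n)=n$. We prove the conjecture of Schinzel that the degree of $k(P_1,\dots,P_N)$ grows exponentially with $N$, unless the monodromy group of $t$ is abelian and all finite critical values of $t$ are rational numbers. We deduce the conjecture of Bilu and Luca that the number of distinct fields among $k(P_1),\dots,k(P_N)$ always has order $N$. For instance, the degree of $\Q(\sqrt{f(1)},\dots,\sqrt{f(N)})$ grows exponentially for every irreducible non-linear polynomial $f\in\Z[x]$.
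\end{abstract}

\section{Introduction}

In \cite{dz1} R. Dvornicich and U. Zannier estimated the degree of the field generated by the values of an algebraic function at consecutive integers. Let $X$ be a smooth projective geometrically irreducible curve over $\Q$, let $t\in\Q(X)$ be a function of degree at least two, and for each $n\geq 1$ let $P_n\in X(\overline\Q)$ be any point with $t(P_n)=n$. They showed that
\begin{equation}\label{dz}
[\Q(P_1,\dots,P_N):\Q]\geq \exp(cN/\log N)
\end{equation}
for some $c>0$ and all large $N$. The field $\Q(\sqrt1,\dots,\sqrt N)$ shows that \eqref{dz} cannot be improved in general. Call $t$ {\it exceptional} if its geometric monodromy group is abelian and all its finite critical values belong to $\Q$. By Kummer theory, \eqref{dz} is sharp up to the value of $c$ for every exceptional $t$. A. Schinzel conjectured (see \cite{dz1}, \cite{dz2}, \cite{bl1}) that in all other cases
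\begin{equation}\label{sch}
[\Q(P_1,\dots,P_N):\Q]\geq \exp(cN).
\end{equation}
This statement is also called the strong diversity conjecture. Two cases of it were established by Dvornicich and Zannier: the case where some critical value has degree two or three over $\Q$ (\cite{dz1}), and the case where all finite critical values are rational and the monodromy group satisfies an additional hypothesis (\cite{dz2}).

The proof of \eqref{dz} rests on finding primes which ramify in $\Q(P_n)$ and in none of the preceding fields. If $f$ is the minimal polynomial of a critical value, then a large prime dividing $f(n)$ exactly once is ramified in the fibre over $n$. However, there are only about $N/\log N$ primes up to $N$. For bigger primes one meets the problem of large square factors of $f(n)$, which the classical methods solve only for $\deg f\leq 3$ (see \cite{ho}). If all finite critical values are rational, the difficulty is different: only $O(N/\log N)$ primes ramify in $\Q(P_1,\dots,P_N)$ at all.

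A related problem is to count the distinct fields among $\Q(P_1),\dots,\Q(P_N)$. Inequality \eqref{dz} provides $\gg N/\log N$ of them, and the weak diversity conjecture of Yu. Bilu and F. Luca \cite{bl1} predicts $\gg N$. The best general estimate known to us is $N/(\log N)^{1-\varepsilon}$ with some $\varepsilon>0$, obtained in \cite{bl1}. The conjecture holds for exceptional $t$ (\cite{bl2}), and for $t$ with at least three poles it follows from the bounds for integral points in \cite{cz}. H. Hasson and A. Obus \cite{hob} derived it in general from the $abc$ conjecture. For the fields $\Q(\sqrt{f(n)})$ the question had been studied in \cite{cgt}.

Here we prove both conjectures unconditionally. The group-theoretic part of our proof resembles the argument by which F. Pakovich \cite[Proposition 3.1]{pak} shows that a curve $P(x)-Q(y)=0$ is irreducible if $P$ and $Q$ have at most one common critical value. In that argument the monodromy acts on the product of the fibres. A loop around a critical value of only one of the coverings moves only one coordinate, and one of the loops can be discarded since the product of all loops is trivial. We apply the second observation to $t$ and an analogue of the first to a product of $N$ fibres of $t$, with inertia groups of primes in the role of loops, and look for elements which move a bounded number of coordinates. If $t$ has an irrational critical value, such elements come from single primes $p>N$, as in \cite{dz1}. Otherwise we obtain them as commutators attached to pairs of primes $p,q>\sqrt N$.

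The method works over any number field $k\subset\C$. From now on $X$ is a smooth projective geometrically irreducible curve over $k$, the function $t\in k(X)$ has degree at least two, and $P_n\in X(\overline\Q)$, $n\geq1$, are arbitrary points with $t(P_n)=n$. The definition of an exceptional function is unchanged. Let $\Delta\in\Z[x]$ be a primitive polynomial of the least degree vanishing at all finite critical values of $t$, and set $R=\deg\Delta$. For $k=\Q$ this is simply the number of finite critical values. Schinzel's conjecture is contained in the following statement.

\begin{theorem}\label{t1}
If $t$ is not exceptional, then for all sufficiently large $N$
$$[k(P_1,\dots,P_N):k]\geq \exp\left(\frac{N}{200R^2}\right).$$
\end{theorem}

Theorem \ref{t1} leads to the weak diversity conjecture.

\begin{theorem}\label{t2}
For every $t$ of degree at least two there exists $c>0$ such that for all sufficiently large $N$ at least $cN$ of the fields $k(P_1),\dots,k(P_N)$ are distinct.
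\end{theorem}

The main arithmetic ingredient is a substitute for results on squarefree values, valid for polynomials of any degree. We denote by $v_p$ the $p$-adic valuation.

\begin{theorem}\label{t3}
Let $f\in\Z[x]$ be an irreducible polynomial of degree $d\geq 2$, and let $\ell\geq2$ be an integer. Then for all sufficiently large $N$ there are at least $N/(128d)$ positive integers $n\leq N$ for which there exists a prime $p>N$ with $v_p(f(n))\not\equiv 0 \pmod \ell$.
\end{theorem}

The proof of Theorem \ref{t3} uses several classical tools. The contribution of the primes $p\leq N$ is estimated by the method of Chebyshev and Nagell \cite{nag}. The passage from $f(n)=sy^\ell$ to an equation in the field generated by a root of $f$ goes back to Siegel, and spacing arguments for its solutions are familiar from work on power-free values (see \cite{nair}, \cite{hel}). Spacing of single solutions disposes of the range $s=o(N)$, which just fails to be enough. The additional step is a spacing estimate for {\it pairs} of solutions (Proposition \ref{pairs}). Combined with a count of quadruples in the spirit of Erd\H os \cite{er}, it allows us to reach $s\leq N^{1+\eta}$ with a fixed $\eta>0$.

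Section 2 describes the Galois action on a product of fibres and gives two conditions under which its orbits are exponentially long. Section 3 contains the proof of Theorem \ref{t3}. Theorems \ref{t1} and \ref{t2} are proved in Section 4.

\section{The fields $E_n$ and the group $\Gamma(T)$}

Let $z_1,\dots,z_r$ be the finite critical values of $t$, and let $G$ be its geometric monodromy group. A standard system of loops around $z_1,\dots,z_r,\infty$ gives generators $g_1,\dots,g_r,g_\infty$ of $G$ with $g_1\cdots g_rg_\infty=1$. Hence
\begin{equation}\label{gen}
G=\langle g_1,\dots,g_r\rangle,\qquad g_i\neq1,\quad 1\leq i\leq r.
\end{equation}
In particular, $r\geq1$. Denote by $f_i\in\Z[x]$ the primitive minimal polynomial of $z_i$ over $\Q$. Up to sign, $\Delta$ is the product of the distinct $f_i$.

If $k$ is replaced by a finite extension, then $R$ does not change, while the degree in Theorem \ref{t1} and the number of fields in Theorem \ref{t2} cannot increase. We therefore assume that $z_1,\dots,z_r\in k$ and that $k$ is algebraically closed in the Galois closure $E$ of $k(X)/k(t)$. Then $\Gal(E/k(t))=G$, and $g_i$ generates an inertia group over $z_i$.

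For a positive integer $n$ with $\Delta(n)\neq0$ let $E_n\subset\overline\Q$ be the residue field of $E$ at a place over $t=n$. It is generated over $k$ by the points of $t^{-1}\{n\}$, and $\Gal(E_n/k)$ is identified with a decomposition subgroup of $G$. We call $n$ {\it generic} if this subgroup is the whole of $G$. For such $n$ the points of $t^{-1}\{n\}$ are conjugate over $k$, so that $E_n$ is the normal closure of $k(P_n)$ over $k$. By Hilbert's irreducibility theorem (see \cite[\S\S 3.2--3.4]{se}), all but $o(N)$ of the positive integers $n\leq N$ are generic.

The ramification of $E_n$ is described by the specialization theorem of Beckmann (\cite[Proposition 4.2]{be}, see also \cite{con}, \cite{leg}). The point $\infty$ plays no role in it here, since an integer does not reduce to $\infty$ modulo any prime.

\begin{proposition}[\cite{be}]\label{beck}
There is a finite set $S$ of primes of $k$ such that the following holds for every prime $\mf p\notin S$ and every generic $n$. If $v_{\mf p}(n-z_i)=0$ for all $i$, then $\mf p$ is unramified in $E_n$. If $v_{\mf p}(n-z_i)=v>0$, then the inertia groups of the primes of $E_n$ over $\mf p$ are conjugate in $G$ to $\langle g_i^v\rangle$. \qed
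\end{proposition}

To pass from primes of $k$ to rational primes we use a standard fact.

\begin{lemma}\label{ded}
Let $f\in\Z[x]$ be irreducible, let $\theta$ be a root of $f$, and let $p$ be a prime dividing neither the leading coefficient nor the discriminant of $f$. Let $n\in\Z$, $f(n)\neq0$, and $v=v_p(f(n))$. If $v=0$, then $n-\theta$ is a unit at all primes of $\Q(\theta)$ over $p$. If $v>0$, then it is a unit at all these primes except one. The remaining prime $\mf p$ has norm $p$, and $v_{\mf p}(n-\theta)=v$.
\end{lemma}

\begin{proof}
The integral closure of $\Z_{(p)}$ in $\Q(\theta)$ is $\Z_{(p)}[\theta]$, and the quotient of this ring by $(n-\theta)$ is $\Z/p^v\Z$.
\end{proof}

For a generic $n$ and a rational prime $p$ let $I_p(n)$ be the subgroup of $G=\Gal(E_n/k)$ generated by the inertia groups of all primes of $E_n$ over $p$. It is a normal subgroup. Fix $p_0$ such that every prime $p>p_0$ is unramified in $k$, lies under no prime of $S$, and divides neither the leading coefficient nor the discriminant of $\Delta$.

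\begin{corollary}\label{in}
Let $n$ be generic and let $p>p_0$ be a prime.

\noindent 1) If $p\nmid\Delta(n)$, then $I_p(n)=1$.

\noindent 2) If $v_p(f_i(n))=v>0$, then $g_i^v\in I_p(n)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{ded} to the polynomials $f_i$. In the first case all the numbers $n-z_i$ are units at the primes of $k$ over $p$. In the second case, since $p$ is unramified in $k$, some prime $\mf p$ of $k$ over $p$ satisfies $v_{\mf p}(n-z_i)=v$. It remains to use Proposition \ref{beck} and the normality of $I_p(n)$.
\end{proof}

Let now $T$ be a finite set of generic integers, let $E_T$ be the compositum of the fields $E_n$, $n\in T$, and set $\Gamma(T)=\Gal(E_T/k)$. This is a subgroup of $G^T$ acting coordinatewise on $\prod_{n\in T}t^{-1}\{n\}$, and it is the counterpart of the group $\Gamma(P,Q)$ of \cite{pak}. The length of the orbit of the point $(P_n)_{n\in T}$ is equal to
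$$D(T)=[k(P_n:\,n\in T):k].$$
By the {\it support} of $\delta\in\Gamma(T)$ we mean the set of $n\in T$ such that $\delta$ is non-trivial on $E_n$.

\begin{lemma}\label{sup}
Suppose that every $n\in T$ belongs to the support of some $\delta_n\in\Gamma(T)$ whose support has at most $w$ elements. Then $D(T)\geq2^{|T|/w}$.
\end{lemma}

\begin{proof}
Choose $n_1\in T$ and delete from $T$ the support of $\delta_{n_1}$. Choose $n_2$ in the remaining set and delete the support of $\delta_{n_2}$, and continue until $T$ is exhausted. We obtain $n_1,\dots,n_u$ with $u\geq|T|/w$ such that $\delta_{n_i}$ is non-trivial on $E_{n_i}$ and trivial on $E_{n_j}$ for $j>i$. Thus $E_{n_i}$ is not contained in $E_{n_{i+1}}\cdots E_{n_u}$. The last field is normal over $k$, and $E_{n_i}$ is the normal closure of $k(P_{n_i})$. Hence $k(P_{n_i})$ is not contained in this field either, and a fortiori it is not contained in $k(P_{n_{i+1}},\dots,P_{n_u})$. So, when $P_{n_u},\dots,P_{n_1}$ are adjoined to $k$ in turn, the degree at least doubles at each step.
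\end{proof}

\begin{proposition}\label{crit}
Let $N>p_0^2$, and let $T$ be a set of generic integers not exceeding $N$.

\noindent 1) If for every $n\in T$ there is a prime $p>N$ with $I_p(n)\neq1$, then $D(T)\geq2^{|T|/R}$.

\noindent 2) If for every $n\in T$ there are distinct primes $p,q>\sqrt N$ with $[I_p(n),I_q(n)]\neq1$, then $D(T)\geq2^{|T|/R^2}$.
\end{proposition}

\begin{proof}
For a prime $p>p_0$ let $\Gamma_p\subseteq\Gamma(T)$ be generated by the inertia groups of the primes of $E_T$ over $p$. Restriction to $E_m$ maps $\Gamma_p$ onto $I_p(m)$. By Corollary \ref{in}, the support of any element of $\Gamma_p$ consists of solutions of the congruence $\Delta(m)\equiv0\pmod p$. These solutions form at most $R$ residue classes modulo $p$.

In the first case, given $n$, take $\delta_n\in\Gamma_p$ which is non-trivial on $E_n$. Since $p>N$, its support has at most $R$ elements.

In the second case take $\gamma\in\Gamma_p$ and $\gamma'\in\Gamma_q$ whose restrictions to $E_n$ do not commute, and let $\delta_n$ be their commutator. The support of $\delta_n$ contains $n$ and lies in the intersection of the supports of $\gamma$ and $\gamma'$. It is therefore covered by at most $R^2$ residue classes modulo $pq$. Since $pq>N$, it has at most $R^2$ elements.

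Both statements now follow from Lemma \ref{sup}.
\end{proof}

\section{Prime divisors of $f(n)$}

Throughout this section $f$, $d$, $\ell$ are as in Theorem \ref{t3}, the integer $N$ is sufficiently large, and implied constants depend on $f$ and $\ell$ only. We may assume that the leading coefficient $a$ of $f$ is positive. Let $\theta$ be a root of $f$, and set
$$K=\Q(\theta),\qquad J=\{n\in\Z:\ N/2<n\leq N\},\qquad \alpha_n=a(n-\theta).$$
The letters $\sigma,\tau$ denote embeddings of $K$ into $\C$, and $\Nm$ denotes the absolute norm of an ideal. The numbers $\alpha_n$ are algebraic integers, and for $n\in J$
\begin{equation}\label{norm}
\Nm(\alpha_n)=a^{d-1}f(n)\asymp N^d.
\end{equation}

\subsection{Equation $(\alpha_n)=\mf s\,\mf y^\ell$}

We begin with a form of Liouville's inequality.

\begin{lemma}\label{liou}
Let $\xi\in K\setminus\Q$ and $(\xi)=\mf u\mf v^{-1}$, where $\mf u,\mf v$ are integral ideals. Then $|\sigma\xi-\tau\xi|\geq(\Nm\mf v)^{-2/d}$ for some $\sigma,\tau$.
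\end{lemma}

\begin{proof}
Let $L\subset\C$ be the normal closure of $K$ and $h=[L:\Q]$. Since $\xi\notin\Q$, some difference $\beta=\sigma\xi-\tau\xi$ is non-zero. The ideal $\beta\,\sigma(\mf v)\tau(\mf v)\mathcal O_L$ is integral, whence $|N_{L/\Q}(\beta)|\geq(\Nm\mf v)^{-2h/d}$. So some conjugate of $\beta$ has modulus at least $(\Nm\mf v)^{-2/d}$, and this conjugate is again a difference of two conjugates of $\xi$.
\end{proof}

The next lemma removes the ambiguity caused by units, ideal classes and roots of unity.

\begin{lemma}\label{box}
There is a constant $C=C(K,\ell)$ with the following property. Let $\beta_j$, $j\in\Lambda$, be elements of $K^*$ such that $(\beta_j)=\mf c\,\mf w_j^\ell$, where $\mf c$ and $\mf w_j$ are fractional ideals and $\mf c$ does not depend on $j$. For all $j$ and $\sigma$ let an $\ell$-th root $b_{j,\sigma}\in\C$ of $\sigma\beta_j$ be given. Then $\Lambda$ can be divided into at most $C$ classes so that for any $i,j$ in the same class there exists $\xi\in K^*$ with
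$$\xi^\ell=\beta_i/\beta_j,\qquad(\xi)=\mf w_i\mf w_j^{-1},\qquad \sigma\xi=b_{i,\sigma}/b_{j,\sigma}\quad\text{for all }\sigma.$$
\end{lemma}

\begin{proof}
Let $V$ be the group of those elements of $K^*$ which generate the $\ell$-th power of a fractional ideal. The quotient $V/K^{*\ell}$ is finite, because the class group is finite and the unit group is finitely generated. All the ratios $\beta_i/\beta_j$ lie in $V$, so the $\beta_j$ occupy at most $|V/K^{*\ell}|$ cosets of $K^{*\ell}$.

Fix a representative $\gamma$ of each such coset, and write $\beta_j=\gamma\xi_j^\ell$ with $\xi_j\in K^*$ for the $\beta_j$ lying in it. Then $b_{j,\sigma}/\sigma\xi_j$ is an $\ell$-th root of $\sigma\gamma$. Hence within one coset the vector $(b_{j,\sigma}/\sigma\xi_j)_\sigma$ takes at most $\ell^d$ values. If $i$ and $j$ give the same coset and the same vector, then $\xi=\xi_i/\xi_j$ has the required properties.
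\end{proof}

We will apply Lemma \ref{box} using the following $\ell$-th roots of $\sigma\alpha_n$, $n\in J$, defined by the principal branch:
\begin{equation}\label{root}
b_\sigma(n)=(an)^{1/\ell}\left(1-\frac{\sigma\theta}{n}\right)^{1/\ell}
=(an)^{1/\ell}\exp\left(-\frac{\sigma\theta}{\ell n}+O(N^{-2})\right).
\end{equation}

\begin{proposition}\label{single}
Let $\mf s$ be an integral ideal. Then the number of $n\in J$ such that $(\alpha_n)=\mf s\,\mf y_n^\ell$ for some integral ideal $\mf y_n$ is $O(1)$, uniformly in $\mf s$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{box} to these $\alpha_n$ and the roots \eqref{root}. Let $m\neq n$ belong to the same class, and let $\xi$ be the corresponding element. Since $\theta$ is irrational, so is $\xi^\ell=(m-\theta)/(n-\theta)$, and thus $\xi\notin\Q$. By \eqref{root},
$$\sigma\xi=\left(\frac mn\right)^{1/\ell}\left(1-\frac{\sigma\theta}{\ell}\left(\frac1m-\frac1n\right)+O(N^{-2})\right),$$
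so that $|\sigma\xi-\tau\xi|\ll|m-n|N^{-2}$ for all $\sigma,\tau$. On the other hand, $(\xi)=\mf y_m\mf y_n^{-1}$, and $\Nm\mf y_n\ll N^{d/2}$ by \eqref{norm}. By Lemma \ref{liou}, $|\sigma\xi-\tau\xi|\gg N^{-1}$ for some $\sigma,\tau$. Hence $|m-n|\gg N$, and each class has $O(1)$ elements.
\end{proof}

\begin{proposition}\label{pairs}
Let $d\geq3$ and $W\subseteq J$. Suppose that for each $n\in W$ we are given a factorization $(\alpha_n)=\mf s_n\mf y_n^\ell$ into integral ideals with $\Nm\mf s_n\geq N^{1/2}$. Then for any fractional ideal $\mf c$ the number of pairs $(m,n)\in W^2$ such that
\begin{equation}\label{pair}
m\neq n,\qquad \mf s_m=\mf c\,\mf s_n
\end{equation}
is $O(N^{1-1/d})$, uniformly in $\mf c$, in $W$ and in the factorizations.
\end{proposition}

\begin{proof}
For a pair satisfying \eqref{pair} we have $(\alpha_m/\alpha_n)=\mf c\,(\mf y_m\mf y_n^{-1})^\ell$. Apply Lemma \ref{box} to the set of these pairs, the elements $\alpha_m/\alpha_n$ and the roots $b_\sigma(m)/b_\sigma(n)$. If $(m,n)$ and $(m',n')$ are distinct pairs of the same class, we obtain $\xi\in K^*$ such that
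$$\xi^\ell=\frac{(m-\theta)(n'-\theta)}{(n-\theta)(m'-\theta)},\qquad
(\xi)=\frac{\mf y_m\mf y_{n'}}{\mf y_n\mf y_{m'}},\qquad
\sigma\xi=\frac{b_\sigma(m)b_\sigma(n')}{b_\sigma(n)b_\sigma(m')}.$$

We claim that $\xi\notin\Q$. Otherwise
$$(m-x)(n'-x)-\xi^\ell(n-x)(m'-x)$$
is a polynomial over $\Q$ of degree at most two which vanishes at $\theta$. Since $d\geq3$, it is zero, and so $m,n'$ coincide with $n,m'$ in some order. As $m\neq n$, this gives $(m,n)=(m',n')$, a contradiction.

By \eqref{norm} and the hypothesis, $(\Nm\mf y_j)^2\leq(\Nm\mf y_j)^\ell\ll N^{d-1/2}$ for all $j\in W$. Hence $\Nm(\mf y_n\mf y_{m'})\ll N^{d-1/2}$, and by Lemma \ref{liou} there are $\sigma,\tau$ with
\begin{equation}\label{low}
|\sigma\xi-\tau\xi|\gg N^{-2+1/d}.
\end{equation}
Now set $\lambda=1/m-1/n$ and $\lambda'=1/m'-1/n'$. Both numbers lie in $[-1/N,1/N]$, and \eqref{root} shows that for every $\sigma$
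$$\sigma\xi=\left(\frac{mn'}{nm'}\right)^{1/\ell}\left(1-\frac{\sigma\theta}{\ell}(\lambda-\lambda')+O(N^{-2})\right).$$
The first factor is bounded and independent of $\sigma$, whence
\begin{equation}\label{up}
|\sigma\xi-\tau\xi|\ll|\lambda-\lambda'|+N^{-2}.
\end{equation}
For large $N$, inequalities \eqref{low} and \eqref{up} give $|\lambda-\lambda'|\gg N^{-2+1/d}$. Thus the numbers $1/m-1/n$ attached to the pairs of one class are spaced at distances $\gg N^{-2+1/d}$ in an interval of length $2/N$. Each class therefore contains $O(N^{1-1/d})$ pairs.
\end{proof}

\subsection{Primes $p>N$ dividing $f(n)$}

Let $\rho(q)$ be the number of roots of $f$ modulo $q$. We need two classical facts (see \cite{nag}): the values $\rho(p^j)$ at prime powers are bounded by a constant depending only on $f$, and
\begin{equation}\label{mert}
\sum_{p\leq x}\frac{\rho(p)\log p}{p}=\log x+O(1).
\end{equation}
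Recall also that $K$ has $O(x)$ integral ideals of norm at most $x$.

For $n\in J$ write $(\alpha_n)=\mf s_n\mf r_n$, where $\mf s_n$ is composed of prime ideals lying over primes $p\leq N$, and $\mf r_n$ of prime ideals lying over primes $p>N$. Set
$$s_n=\Nm\mf s_n,\qquad \eta=\frac1{32d},$$
and let $\Pi$ be the set of primes $p$ with $N^{2\eta}<p\leq N^{16\eta}$.

\begin{lemma}\label{cheb}
1) We have $\sum_{n\in J}\log s_n\leq|J|\log N+O(N)$.

\noindent 2) For at least $\frac23|J|$ integers $n\in J$ the number $f(n)$ has a prime divisor in $\Pi$.
\end{lemma}

\begin{proof}
For $N\geq a$ we have $s_n=a^{d-1}\prod_{p\leq N}p^{v_p(f(n))}$. A prime power $p^j$ divides $f(n)$ for at most $\rho(p^j)(|J|p^{-j}+1)$ integers $n\in J$, and only exponents $j\ll\log N/\log p$ occur. The terms $\rho(p^j)|J|p^{-j}\log p$ with $j\geq2$ contribute $O(N)$ in total. Therefore
$$\sum_{n\in J}\log s_n\leq|J|\sum_{p\leq N}\frac{\rho(p)\log p}{p}+O(N)+O(\pi(N)\log N),$$
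and the first statement follows from \eqref{mert}.

For the second statement we use Tur\'an's second moment argument. By \eqref{mert} and partial summation,
$$\mu=\sum_{p\in\Pi}\frac{\rho(p)}p=\log8+o(1).$$
Let $\omega(n)$ be the number of primes in $\Pi$ dividing $f(n)$. Since $|\Pi|^2\leq N^{1/d}=o(N)$, counting in residue classes modulo $p$ and $pq$ gives
$$\sum_{n\in J}\omega(n)=(\mu+o(1))|J|,\qquad\sum_{n\in J}\omega(n)^2\leq(\mu^2+\mu+o(1))|J|.$$
By the Cauchy--Schwarz inequality, the proportion of $n\in J$ with $\omega(n)>0$ is at least $\mu/(\mu+1)-o(1)$. This exceeds $2/3$ for large $N$, because $\log8>2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{t3}.} Let $B$ be the set of $n\in J$ such that $\ell$ divides $v_p(f(n))$ for every prime $p>N$, and write $|B|=(1-x)|J|$. As $|J|\geq N/2$, it suffices to show that $x\geq\eta/2$. By Lemma \ref{ded}, for $n\in B$ the ideal $\mf r_n$ is an $\ell$-th power, so that
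$$(\alpha_n)=\mf s_n\mf y_n^\ell,\qquad n\in B.$$
We show that $s_n$ is large for most $n\in B$ and then compare this with the first part of Lemma \ref{cheb}.

First, Proposition \ref{single} implies that
\begin{equation}\label{small}
|\{n\in B:\ s_n\leq N/\log N\}|\ll N/\log N.
\end{equation}

Next, let $W$ be the set of $n\in B$ such that $N/\log N<s_n\leq N^{1+\eta}$ and $f(n)$ has a prime divisor in $\Pi$. We claim that
\begin{equation}\label{mid}
|W|\ll N^{1-\eta/2}.
\end{equation}
If $d=2$, then $W$ is empty. Indeed, for $n\in B$ either $\mf y_n=(1)$, and then $s_n\gg N^2$ by \eqref{norm}, or $\Nm\mf y_n>N$, and then $s_n\ll1$.

Let $d\geq3$. By Lemma \ref{ded}, for each $n\in W$ we can fix a factorization $\mf s_n=\mf p_n\mf b_n$, where $\mf p_n$ is a prime ideal whose norm belongs to $\Pi$ and $\mf b_n$ is an integral ideal. Then $\Nm\mf b_n\leq N^{1-\eta}$, so $\mf b_n$ takes $O(N^{1-\eta})$ values. By the Cauchy--Schwarz inequality,
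\begin{equation}\label{cs}
|W|^2\ll N^{1-\eta}\,|\{(m,n)\in W^2:\ \mf b_m=\mf b_n\}|.
\end{equation}
At most $N$ of the pairs on the right have $m=n$. Each of the others satisfies \eqref{pair} with $\mf c=\mf p_m\mf p_n^{-1}$. There are $O(N^{32\eta})=O(N^{1/d})$ ideals $\mf c$ of this form, and by Proposition \ref{pairs} each of them accounts for $O(N^{1-1/d})$ pairs. So the total number of pairs in \eqref{cs} is $O(N)$, which proves \eqref{mid}.

By \eqref{small}, at least $(1-x-o(1))|J|$ integers $n\in B$ satisfy $s_n>N/\log N$. By \eqref{mid} and the second part of Lemma \ref{cheb}, at least $(2/3-x-o(1))|J|$ of these satisfy even $s_n>N^{1+\eta}$. Since $s_n\geq1$ for all $n\in J$, it follows that
$$\sum_{n\in J}\log s_n\geq\left(1-x+\eta\left(\frac23-x\right)-o(1)\right)|J|\log N.$$
The first part of Lemma \ref{cheb} now gives $(1+\eta)x\geq2\eta/3-o(1)$. As $\eta\leq1/64$, we conclude that $x\geq\eta/2$ for large $N$. \qed

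\section{Fields $k(P_1,\dots,P_N)$ and $k(P_n)$}

We return to the notation and assumptions of Section 2.

\subsection{Degree of $k(P_1,\dots,P_N)$}

\noindent{\it Proof of Theorem \ref{t1}.} It is enough to find a set $T$ of generic integers not exceeding $N$ such that $\log D(T)\geq N/(200R^2)$.

Assume first that some $z_i$ is irrational, so that $2\leq\deg f_i\leq R$. Let $\ell\geq2$ be the order of $g_i$, and let $T$ be the set of generic $n\leq N$ for which there is a prime $p>N$ with $v_p(f_i(n))\not\equiv0\pmod\ell$. By Theorem \ref{t3},
$$|T|\geq\frac N{128R}-o(N).$$
For such $n$ and $p$, Corollary \ref{in} shows that $I_p(n)$ contains a non-trivial power of $g_i$. By the first part of Proposition \ref{crit},
$$\log D(T)\geq\frac{\log2}{128}\cdot\frac N{R^2}-o(N),$$
and it remains to note that $(\log2)/128>1/200$.

Assume now that all $z_i$ are rational. Then the polynomials $f_1,\dots,f_r$ are linear and $\Delta=\pm f_1\cdots f_r$. Since $t$ is not exceptional, $G$ is not abelian. By \eqref{gen}, there are $i\neq j$ such that $g_i$ and $g_j$ do not commute. Fix $A\geq1$, independent of $N$, such that
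\begin{equation}\label{A}
|f_h(n)|\leq AN,\qquad 1\leq n\leq N,\quad 1\leq h\leq r.
\end{equation}
Consider the primes $p$ with $\sqrt{AN}<p\leq N$. By \eqref{A}, a non-zero value $f_i(n)$, $1\leq n\leq N$, is divisible by at most one of them, and only to the first power. For large $N$, each of these primes divides at least $N/p-2$ such values. So by Mertens' theorem the number of $n\leq N$ with $v_p(f_i(n))=1$ for some $p>\sqrt N$ is at least
$$\sum_{\sqrt{AN}<p\leq N}\left(\frac Np-2\right)=(\log2+o(1))N.$$
The same holds for $f_j$.

Let $T$ be the set of generic $n\leq N$ for which there are primes $p,q>\sqrt N$ with $v_p(f_i(n))=v_q(f_j(n))=1$. By the above,
$$|T|\geq(2\log2-1-o(1))N\geq N/3.$$
For large $N$ the primes $p$ and $q$ are distinct, because a common prime divisor of $f_i(n)$ and $f_j(n)$ divides the discriminant of $\Delta$. By Corollary \ref{in}, $g_i\in I_p(n)$ and $g_j\in I_q(n)$, and therefore $[I_p(n),I_q(n)]\neq1$. The second part of Proposition \ref{crit} gives
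$$\log D(T)\geq\frac{\log2}{3}\cdot\frac N{R^2},$$
which completes the proof. \qed

\medskip

The degree of $k(P_1,\dots,P_N)$ over $k$ is at most $(\deg t)^N$. Thus its logarithm has the exact order $N$ for every non-exceptional $t$.

\subsection{Number of distinct fields $k(P_n)$}

\noindent{\it Proof of Theorem \ref{t2}.} If exactly $u$ of the fields $k(P_1),\dots,k(P_N)$ are distinct, then their compositum has degree at most $(\deg t)^u$ over $k$. For non-exceptional $t$, Theorem \ref{t1} therefore gives
$$u\geq\frac{N}{200R^2\log\deg t}.$$

For exceptional $t$ and $k=\Q$ the statement is due to Bilu and Luca \cite{bl2}. For completeness we give a short argument for any $k$. The polynomials $f_i$ are again linear, and we fix $A$ as in \eqref{A}. Since $f_i$ is injective and does not vanish at generic integers, for every $q\geq1$ there are at most $2AN/q$ generic $n\leq N$ with $q\mid f_i(n)$.

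For a generic $n$ let $M_n$ be the product of all primes $p>p_0$ with $I_p(n)\neq1$. This number is determined by $E_n$, and hence by the field $k(P_n)$. By the first part of Corollary \ref{in}, $u_n=|\Delta(n)|/M_n$ is a positive integer. A prime $p>p_0$ divides at most one of the numbers $f_i(n)$. If it divides this number exactly once, then $p\mid M_n$ by the second part of Corollary \ref{in}, and so $p\nmid u_n$. Consequently,
$$\log u_n\leq2\sum_{i=1}^r\ \sideset{}{'}\sum_{p^j\mid f_i(n)}\log p,$$
where the prime on the sum restricts it to the prime powers $p^j$, $j\geq1$, with $p\leq p_0$ or $j\geq2$. The series $\sum'p^{-j}\log p$ converges, so the sum of $\log u_n$ over the generic $n\leq N$ is $O(N)$.

Hence there is a constant $U$ such that, for large $N$, at least $N/2$ generic integers $n\leq N$ satisfy $u_n\leq U$. For a given value of $M_n$, the equations $\Delta(n)=\pm vM_n$ with $1\leq v\leq U$ have at most $2UR$ solutions altogether. So these integers give at least $N/(4UR)$ distinct fields $k(P_n)$. \qed

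\medskip

Theorem \ref{t2} determines the order of magnitude of the number of distinct fields, but not its asymptotics. For the fields $\Q(\sqrt{f(n)})$, where $f$ is a polynomial of degree at least two without multiple roots, this number is expected to be $(1+o(1))N$, and in \cite{cgt} this is deduced from the $abc$ conjecture. Our argument does not give this sharper statement.

\end{document}
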